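\documentclass[12pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathrm{Homeo}_{+}(\Sp,m)}

\begin{document}

\title[Amenable actions on the sphere]{Invariant sets for\\ amenable actions on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37E30, 37C85, 37B05; Secondary: 37E45, 20F65}
\thanks{Keywords: amenable group, minimal action, area-preserving homeomorphism, rotation number, horseshoe}

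\begin{abstract}
We prove that an amenable group of area-preserving homeomorphisms of the $2$-sphere is virtually abelian, unless a finite index subgroup preserves a non-empty open set that does not have full area. No differentiability or finite generation is assumed. As a consequence, no amenable group acts minimally by homeomorphisms on the sphere, the projective plane or the Sierpi\'nski carpet.
\end{abstract}

\maketitle

\section{Introduction}

The topology of the sphere forces groups that are close to being commutative to have finite orbits. Lima \cite{Li} and Plante \cite{Pl} found global fixed points for connected abelian and nilpotent Lie groups. Discrete groups of $C^{1}$-diffeomorphisms were treated by Bonatti \cite{Bo} and Franks, Handel and Parwani \cite{FHP} in the abelian case, and by Rib\'on \cite{Ri} in the nilpotent case. On the torus, Firmo and Rib\'on \cite{FR} obtained global fixed points for nilpotent groups from a condition on rotation vectors of invariant measures.

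Invariant measures are available for every amenable group, so it is natural to ask what remains of these theorems in that generality. Finite orbits do not remain: the affine group of the line acts without finite orbits on every compact surface \cite{Li,Pl}. The weakest conclusion one can hope for is a proper closed invariant set. To our knowledge even this was open. For distal actions it was proved by Shi \cite{Sh}; see also Shi and Xu \cite{SX}. We prove it in general.

\begin{teo}\label{teo:min}
No amenable group acts minimally by homeomorphisms on $\Sp$.
\end{teo}

The arguments for nilpotent groups proceed by induction on the fixed point sets of normal subgroups. An amenable group may be simple, so another method is needed. We use a structure theorem for conservative actions.

\medskip
\noindent{\it Conventions}. Groups are discrete. We denote by $m$ the area on $\Sp$, normalized by $m(\Sp)=1$, and by $\Hm$ the group of homeomorphisms that preserve $m$ and the orientation. A \emph{free subgroup} is always non-abelian. A \emph{continuum} is a non-empty compact connected set. Limits of compact sets are Hausdorff limits.

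\medskip
We say that a group of area-preserving homeomorphisms is \emph{reducible} if some finite index subgroup preserves a non-empty open set of area less than $1$. Otherwise it is \emph{irreducible}.

\begin{teo}\label{teo:main}
An irreducible amenable group of area-preserving homeomorphisms of $\Sp$ is virtually abelian.
\end{teo}

This is a version for homeomorphisms of the theorem of Birman, Lubotzky, McCarthy and Ivanov on irreducible subgroups of mapping class groups \cite{BLM,Mc,Iv}. Franks and Handel \cite{FH} obtained the same conclusion for groups of analytic area-preserving diffeomorphisms with an infinite normal solvable subgroup.

Reducible amenable groups need not be virtually solvable, as one sees by using rotations of finite order in nested discs. The theorem also fails on the torus. For $\alpha$ irrational, the maps $(x+\alpha,y)$ and $(x,y+x)$ generate a Heisenberg group that acts minimally.

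A group containing an element whose powers are all ergodic is irreducible. We thus obtain the following corollary.

\begin{cor}
An amenable group of area-preserving homeomorphisms of $\Sp$ that contains a totally ergodic element is virtually abelian.
\end{cor}

The dynamical part of the proof requires only the absence of free subgroups. Recall that every element of $\Hm$ has at least two fixed points. It is a \emph{pseudo-rotation} if it has exactly two periodic points. In section \ref{sec:graph} we define a Gromov hyperbolic graph $\mathcal G$ on which $\Hm$ acts.

\begin{teo}\label{teo:tri}
Let $G$ be an irreducible subgroup of $\Hm$ without free subgroups. Then every element of $G$ has finite order, is a pseudo-rotation, or acts on $\mathcal G$ as a hyperbolic isometry.
\end{teo}

Let us describe the proofs. If an element is of none of the first two types, then by the forcing theory of Le Calvez and Tal \cite{LT} it either twists arbitrarily thin invariant annuli or has a horseshoe. In section \ref{sec:rot} we show that two twisted annuli that cross produce a free subgroup. In section \ref{sec:horse} we associate to a horseshoe a partition of $\Sp$ into continua, and we show that a piece of positive area produces a free subgroup or makes the group reducible. If all pieces have zero area, the element is hyperbolic on $\mathcal G$.

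Amenability then removes the hyperbolic elements from the derived group of a finite index subgroup. The other two types are removed by means of a linear representation, constructed in section \ref{sec:rep}. We do not know whether amenability can be weakened to the absence of free subgroups in Theorem \ref{teo:main}.

\section{Preliminaries}

We use the ping-pong lemma in the following form. Let $f,h$ act on a set with non-empty subsets $\mathcal X,\mathcal X'$ such that $\mathcal X'\not\subset\mathcal X$. If $f^{n}\mathcal X'\subset\mathcal X$ and $h^{n}\mathcal X\subset\mathcal X'$ whenever $|n|$ is large, then $\langle f,h\rangle$ has a free subgroup.

\begin{lem}\label{lem:red}
Let $G\subset\Hm$ and let $E$ be a Borel set of positive area that is not dense. Suppose that one of the following conditions holds modulo null sets:
\begin{itemize}
\item for every $g\in G$, either $gE=E$ or $gE\cap E=\emptyset$;
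\item for every $g\in G$, either $gE=E$ or $gE\cup E=\Sp$.
\end{itemize}
Then $G$ is reducible.
\end{lem}

\begin{proof}
Both $E$ and its complement have positive area, so $E$ has finitely many translates modulo null sets. Hence a finite index subgroup preserves the support of $m|_{E}$. The complement of this support is the required open set.
\end{proof}

A \emph{rectangle} in a surface is an embedded copy of $[0,1]^{2}$. A \emph{vertical subrectangle} of $R$ is a rectangle in $R$ whose top and bottom lie in those of $R$. A rectangle $Q$ is \emph{Markov over} $R$ if there is a chart $(x,y)$ around $Q\cup R$ in which
\[ R=[0,1]^{2},\qquad Q\subset R\cup\{x<0\}\cup\{x>1\}, \]
and the two lateral sides of $Q$ lie one in $\{x<0\}$ and the other in $\{x>1\}$.

\begin{defi}\label{def:horse}
A \emph{horseshoe} for $a\in\Hm$ consists of:
\begin{itemize}
\item a covering $\pi:\Sigma\to U$ of an $a$-invariant open set, and a rectangle $R\subset\Sigma$; we denote by $d$ the maximal cardinal of a fiber of $\pi|_{R}$ and put $\ell=4d+6$;
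\item lifts $F_{1},\ldots,F_{2\ell}$ of $a|_{U}$ such that the sets $F_{j}(R)$ are pairwise disjoint, and so are the sets $F_{j}^{-1}(R)$;
\item vertical subrectangles $V_{j}$ of $R$ such that $F_{j}(V_{j})$ is Markov over $R$.
\end{itemize}
\end{defi}

Let $f\in\Hm$ fix two points $p,q$. Denote $\A=\Sp\setminus\{p,q\}$ and choose a lift of $f|_{\A}$ to the universal covering. A point $z\in\A$ is \emph{non-escaping} if its positive orbit accumulates in $\A$. Its \emph{rotation number} $\rho(z)$ is the limit, when it exists, of the mean angular displacement along the sequences of times at which the orbit lies in a compact subset of $\A$.

Two points of $\Sp$ are \emph{Birkhoff related} if the orbit of any neighborhood of one meets every neighborhood of the other. The \emph{Birkhoff classes} are the classes of the equivalence relation this generates. Since area is preserved, they are the Birkhoff recurrence classes of \cite{LT}.

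\begin{teo}[Le Calvez and Tal {\cite[Theorems A and B]{LT}}]\label{teo:LT}
Suppose that no power of $f$ has a horseshoe. Then $\rho$ is defined, invariant and continuous on the set of non-escaping points. It is constant on the non-escaping points of each Birkhoff class.
\end{teo}

\begin{rem}
The hypothesis in \cite{LT} is the absence of topological horseshoes. There it is used through the fundamental theorem of that paper, in order to exclude transverse self-intersections of trajectories. Our hypothesis excludes them too.

Indeed, a transverse self-intersection gives a rectangle $R$ in the universal covering of an invariant open set, a deck transformation $T\neq Id$, and a lift $F$ of a power of $f$ that commutes with $T$, such that $F(R)$ has Markovian intersections with two different translates $T^{i}R$. This is the construction of \cite[Section 3]{LT}; see \cite[Section 9.2]{GM} and \cite[Section 3]{Gu} for this language. Markovian intersections can be composed \cite[Proposition 9.12]{GM}. So for large $k$ the rectangle $F^{k}(R)$ has Markovian intersections with as many pairwise disjoint translates $T^{i}R$ as we wish. The lifts $T^{-i}F^{k}$ then satisfy Definition \ref{def:horse}.
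\end{rem}

We need two more results on the annulus.

\begin{teo}[Franks \cite{Fr}, see {\cite[Section 9]{LC}}]\label{teo:Fr}
If two recurrent points of $f|_{\A}$ have different rotation numbers, then every rational number strictly between them is the rotation number of a periodic point.
\end{teo}

A \emph{meridian} is an arc from $p$ to $q$.

\begin{teo}[B\'eguin, Crovisier and Le Roux \cite{BCL}]\label{teo:BCL}
A pseudo-rotation $f$ with fixed points $p,q$ has a single rotation number $\theta$, which is irrational. For every $n$ there is a meridian $\gamma$ such that the meridians $f^{j}\gamma$, $0\le j\le n$, are disjoint in $\A$ and cyclically ordered as the points $j\theta\in\R/\Z$.
\end{teo}

Among the meridians parallel and close to $\gamma$ we can always choose one of zero area.

\section{Rotational properties}\label{sec:rot}

In this section $f\in\Hm$ has infinite order and at least three periodic points, and no power of $f$ has a horseshoe. We freely replace $f$ with a power.

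\begin{lem}\label{lem:K}
We can choose fixed points $p,q$ and an invariant continuum $K\subset\A$ on which $\rho$ is not constant.
\end{lem}

\begin{proof}
First we find two different rotation numbers, by an argument of Le Calvez. We can suppose that $f$ fixes three points. There is a maximal isotopy from $Id$ to $f$ that fixes them \cite{BCL2}. The complement of its fixed set carries a foliation transverse to the trajectories \cite{LC}.

Recurrent points are dense, so every leaf meets a positively transverse loop. The winding number of such a loop around a point moving along a leaf is bounded, and it jumps in the same direction at each intersection. Hence no leaf is closed or accumulates on a leaf. Moreover, the two limit sets of a leaf $\phi$ are disjoint continua fixed by the isotopy. Take $p$ in one and $q$ in the other.

Consider a small disc of points whose trajectories cross $\phi$ within two iterates. Almost every point of it returns with positive frequency, and all crossings of $\phi$ have the same sign. Such a point has $\rho\neq0$ for the lift given by the isotopy. A third point fixed by the isotopy has $\rho=0$.

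By Theorems \ref{teo:Fr} and \ref{teo:LT} there are periodic points $z_{1},z_{2},z_{3}$ with different rotation numbers that lie outside the Birkhoff classes of $p$ and $q$. We can suppose that they are fixed. Define
\[ L_{i}=\bigcap_{B}\overline{\bigcup_{n\in\Z}f^{n}(B)}, \]
where $B$ runs over the open discs containing $z_{i}$. This is an invariant continuum in the Birkhoff class of $z_{i}$. Thus the $L_{i}$ are disjoint subsets of $\A$.

If two of them separate $p$ from $q$, let $K$ consist of these two and everything between them. Precisely, we remove from $\Sp$ the components of the complement of their union that contain $p$ and $q$.

Otherwise two of them, say $L_{1}$ and $L_{2}$, do not separate $p$ from $q$. Being disjoint, they are both avoided by some path from $p$ to $q$. This path avoids the orbits of small discs around $z_{1}$ and $z_{2}$. So the closure $K$ of its orbit is an invariant continuum in $\Sp\setminus\{z_{1},z_{2}\}$ that contains $p$ and $q$. The difference $\rho(z_{1})-\rho(z_{2})$ is the winding number of the cross-ratio of $p,q,z_{1},z_{2}$ along an isotopy from $Id$ to $f$, and the cross-ratio is symmetric in the two pairs. Hence $p$ and $q$ have different rotation numbers in $\Sp\setminus\{z_{1},z_{2}\}$. We take $z_{1},z_{2}$ as the new $p,q$.
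\end{proof}

\begin{lem}\label{lem:discs}
Up to changing the sign of $\rho$, there are invariant open discs $D_{c}$, for $c$ in an open interval, with the following properties. They contain $p$ and miss a fixed neighborhood of $q$, we have $\overline{D_{c}}\subset D_{c'}$ for $c<c'$, and $\rho=c$ on $\partial D_{c}$.
\end{lem}

\begin{proof}
The set $\rho(K)$ is a non-trivial interval. Choose $x_{1},x_{2}\in K$ outside the Birkhoff classes of $p$ and $q$, with different irrational rotation numbers. The orbit of a small disc around $x_{i}$ is relatively compact in $\A$, and $\rho$ is close to $\rho(x_{i})$ on its closure. The component $W_{i}$ of this orbit that contains $x_{i}$ is periodic, because area is preserved. We can suppose that it is invariant.

The set $W_{i}$ is essential in $\A$. Otherwise all its recurrent points would have the same integer rotation number, and $\rho(x_{i})$ would be an integer by continuity.

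Suppose that $W_{1}$ separates $p$ from $W_{2}$. Let $P$ be the complement of the component of $\Sp\setminus W_{1}$ containing $q$. Define $Q$ in the same way with $W_{2}$ and $p$. These are disjoint invariant open discs around $p$ and $q$. Up to a change of sign there are $c_{1}<c_{2}$ with $\rho<c_{1}$ on $\partial P$ and $\rho>c_{2}$ on $\partial Q$.

For $c_{1}<c<c_{2}$ the set $P\cup\{z\notin P\cup Q\,;\ \rho(z)<c\}$ is open and invariant, and $\rho=c$ on its boundary. Let $D_{c}$ be its component containing $P$, together with the complementary components of that component that do not contain $Q$.
\end{proof}

\begin{pro}\label{pro:twist}
Let $G$ be a subgroup of $\Hm$ that contains $f$ and has no free subgroups. Then $G$ is reducible.
\end{pro}

\begin{proof}
Let $c$ be a continuity point of $c\mapsto m(D_{c})$. Let $E$ be whichever of $D_{c}$ and its complement has area at most $1/2$. By Lemma \ref{lem:red} it suffices to show that there is no $g\in G$ for which $E$ and $gE$ divide $\Sp$ into four sets of positive area. Suppose that there is one.

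For small $\delta>0$ put
\[ P=D_{c-\delta},\qquad A=\overline{D_{c+\delta}}\setminus D_{c-\delta}, \]
and let $Q$ be the component of $\Sp\setminus\overline{D_{c+\delta}}$ containing $\Sp\setminus D_{c+2\delta}$. If $\delta$ is small enough, each of $P,Q$ meets each of $gP,gQ$.

The \emph{winding} of a path in $\A$ is the absolute value of the total change of its angular coordinate. There is a polygonal path from $p$ to $q$ in $P\cup gP\cup Q$, and the paths in $A$ that avoid it have bounded winding. The same holds with $gQ$ in place of $gP$, and with $g^{-1}$ in place of $g$. So there is $M$ such that every path in the set
\[ \mathcal X=\{\text{paths in $A$ with winding at least $M$}\} \]
meets $gP$, $gQ$, $g^{-1}P$ and $g^{-1}Q$. Put $\mathcal X'=g\mathcal X$ and $h=gfg^{-1}$. A path in $\mathcal X'$ misses $gP$, so $\mathcal X\cap\mathcal X'=\emptyset$.

A path in $\mathcal X'$ meets $P$ and $Q$. Thus it has a subpath $\alpha$ in $A$ joining $\partial D_{c-\delta}$ to $\partial D_{c+\delta}$. The winding of $\alpha$ is less than $M$, since $\alpha$ misses $gP$. On the compact invariant sets $\partial D_{c\pm\delta}$ every invariant measure has rotation number $c\pm\delta$, so the mean displacement converges uniformly there. Therefore $f^{n}\alpha$ has winding at least $2\delta|n|-M-o(|n|)$, uniformly in $\alpha$.

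Consequently, for large $|n|$, the image under $f^{n}$ of a path with a subpath in $\mathcal X'$ has a subpath in $\mathcal X$. The symmetric statement holds for $h$. A path in $\mathcal X'$ has no subpath in $\mathcal X$. The ping-pong lemma gives a free subgroup of $G$, a contradiction.
\end{proof}

\section{Elements with a horseshoe}\label{sec:horse}

Let $a\in\Hm$ have a horseshoe. We partition the sphere into the continua that this horseshoe does not stretch. The construction is in the spirit of the factors of Garc\'{\i}a-Sassi and Tal \cite{GT,GT2}. Lemma \ref{lem:Y} plays the role of Oliveira's lemma on the closure of invariant manifolds \cite{Ol}.

\subsection{The fibers of a horseshoe}

For a compact set $K\subset\Sp$ denote $K_{R}=\pi^{-1}(K)\cap R$. We say that $K$ \emph{crosses horizontally} if $K_{R}$ contains a continuum joining the lateral sides of $R$. We define vertical crossing in the same way. If $K$ does not cross vertically then $K_{R}$ is avoided by a horizontal arc of $R$, and vice versa. With the convention $\sup\emptyset=-\infty$, put
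\begin{align*}
u(K)&=\sup\{n\in\Z\,;\ a^{-n}K\text{ crosses horizontally}\},\\
s(K)&=\sup\{n\in\Z\,;\ a^{n}K\text{ crosses vertically}\},
\end{align*}
and $|K|=\max(u(K),s(K))$. We have $u(aK)=u(K)+1$ and $s(aK)=s(K)-1$.

The compact sets $W_{j}=V_{j}\cap F_{j}^{-1}(R)$ are disjoint. Consider the map $R\to\R/\Z$ equal to $x\circ F_{j}$ on $W_{j}$ and to $0$ elsewhere. It is continuous, vanishes on the lateral sides, and has degree $\pm1$ along horizontal arcs. Up to a change of sign it lifts to a real function $\xi_{j}$ equal to $0$ on the left side and to $1$ on the right side.

In the same way, the vertical coordinate of $V_{j}$, transported to $F_{j}(W_{j})$, gives a function $\eta_{j}$ equal to $0$ on the bottom of $R$ and to $1$ on the top. The degree is again $\pm1$: both degrees are the intersection number of a vertical arc of $R$ with the image of a horizontal arc of $V_{j}$.

Put $\xi=\sum\xi_{j}$ and $\eta=\sum\eta_{j}$. The function $\xi$ takes non-integer values only on the sets $W_{j}$. So a continuum on which $\xi$ oscillates by at least $2$ has a subcontinuum in some $W_{j}$ whose image under $F_{j}$ joins the lateral sides of $R$. Arguing likewise with $\eta$, we obtain for every continuum $C\subset R$
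\begin{equation}\label{equ:osc}
\mathrm{osc}_{C}\,\xi\ge2\ \Rightarrow\ u(\pi C)\ge-1,\qquad
\mathrm{osc}_{C}\,\eta\ge2\ \Rightarrow\ s(\pi C)\ge-1.
\end{equation}
The same argument shows that horizontal crossing is preserved by $a$ and vertical crossing by $a^{-1}$. Since horizontal and vertical crossings intersect,
\begin{equation}\label{equ:meet}
u(K)\ge n\ \text{ and }\ s(L)\ge-n\quad\Rightarrow\quad K\cap L\neq\emptyset.
\end{equation}
Conversely, by projecting a horizontal arc and applying $a^{n}$,
\begin{equation}\label{equ:avoid}
s(L)<-n\quad\Rightarrow\quad L\text{ is avoided by a path $H$ with }u(H)\ge n.
\end{equation}
Everything in this section is symmetric under the exchange of $(a,u,\xi)$ and $(a^{-1},s,\eta)$.

Let $r=\max(|\xi-\ell|,|\eta-\ell|)$. Notice that $r\ge\ell$ on $\partial R$.

\begin{lem}\label{lem:size}
Let $K$ be compact.
\begin{itemize}
\item[$(i)$] If $u(K)\ge1$, then $K_{R}\cap\{|\eta-\ell|\le1\}$ contains a continuum joining the lateral sides. In particular, $|K|\ge1$ implies $r(K_{R})\supset[1,\ell]$.
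\item[$(ii)$] If $K$ is a continuum and $|K|\le-2$, then $r(K_{R})\cap[0,\ell-2]$ is covered by $d$ intervals of length $2$.
\item[$(iii)$] If $K$ is a union of two continua of size $|\cdot|\le-2$, or a limit of such continua, then $|K|\le0$.
\end{itemize}
\end{lem}

\begin{proof}
If $(i)$ fails, some vertical arc avoids $K_{R}\cap\{|\eta-\ell|\le1\}$. It has a subarc on which $\eta$ ranges exactly over $[\ell-1,\ell+1]$. The projection of this subarc misses $K$, which contradicts \eqref{equ:osc} and \eqref{equ:meet}.

In $(ii)$, the oscillation of $r$ on each component of $K_{R}$ is less than $2$ by \eqref{equ:osc}. So a component $C$ that meets $\{r\le\ell-2\}$ misses $\partial R$. It is therefore an intersection of compact open subsets of $\pi^{-1}(K)$. These project to open and closed subsets of $K$, that is, onto $K$. Hence $\pi C=K$, and there are at most $d$ such components.

Finally, $(iii)$ follows from $(i)$ and $(ii)$, because $[1,\ell-3]$ is not covered by $2d$ intervals of length $2$.
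\end{proof}

A continuum $K$ is \emph{inert} if $|K|=-\infty$. By applying $(iii)$ to iterates, we see that a connected union of two inert continua is inert. We also obtain, for continua $K_{j}\to K$,
\begin{equation}\label{equ:lim}
s(K_{j})\to-\infty\ \text{ and }\ \sup_{j}u(K_{j})<\infty\quad\Rightarrow\quad s(K)=-\infty.
\end{equation}
In particular $K$ is inert if $|K_{j}|\to-\infty$. It follows that every point lies in a unique maximal inert continuum. We call these continua the \emph{fibers}. They form an $a$-invariant partition of $\Sp$.

Let $Y$ be the complement of the union of the interiors of the fibers. A connected set disjoint from $Y$ lies in a single fiber. So $Y$ meets the projection of every horizontal arc, and hence $Y$ crosses vertically.

\begin{lem}\label{lem:Y}
\begin{itemize}
\item[$(i)$] If $|K_{j}|\to\infty$, then every limit of the compact sets $K_{j}$ contains $Y$.
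\item[$(ii)$] A continuum with $s=-\infty$ or $u=-\infty$ lies in a single fiber, up to a null set.
\item[$(iii)$] The complement of a fiber is connected.
\end{itemize}
\end{lem}

\begin{proof}
We begin with a remark. Let $C$ be a continuum with $s(C)=-\infty$ and $u(C)<\infty$. Let $(x,y)\in C\times C$ be recurrent for $a^{-1}\times a^{-1}$. Then some limit of the continua $a^{-n}C$, $n\to\infty$, contains $x$ and $y$, and it is inert. So $x$ and $y$ lie in the same fiber. Recall that almost every pair of points is recurrent.

An arc $C$ satisfies $u(C)<\infty$. Indeed, if $u(C)\ge n$ then the maps $F_{j}$ produce $2^{n}$ disjoint horizontal crossings in $C_{R}$. But $\pi|_{R}$ is locally injective and at most $d$ to $1$, and $C$ contains only boundedly many disjoint subarcs of a given diameter.

Now let $B$ be a closed disc with $s(B)=-\infty$. By the remark applied to arcs in $B$, and Fubini's theorem, almost all of $B$ lies in one fiber. Fibers are closed, so all of $B$ does. Thus $s(B)>-\infty$ whenever the interior of $B$ meets $Y$, and likewise $u(B)>-\infty$. Together with \eqref{equ:meet} this gives $(i)$.

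A continuum with $u=\infty$ contains $Y$ by $(i)$, so it crosses vertically. Hence $s=-\infty$ implies $u<\infty$, and the remark gives $(ii)$.

Let $Z$ be a fiber. Every component of $\Sp\setminus Z$ meets $Y$, since otherwise its closure would lie in a fiber meeting $Z$. By \eqref{equ:avoid} there are paths $H_{n}$ that avoid $Z$ and satisfy $u(H_{n})\ge n$. By $(i)$ they eventually meet any two given components. This proves $(iii)$.
\end{proof}

\subsection{Fibers of positive area}

We now compare two homeomorphisms $a,b\in\Hm$ with horseshoes. We distinguish their objects by subscripts.

\begin{lem}\label{lem:free}
Suppose that $Y_{b}$ is not contained in a fiber of $a$. Suppose also that $a$ has a periodic fiber $Z$ with $u_{b}(Z)>-\infty$ and $s_{b}(Z)>-\infty$. Then $\langle a,b\rangle$ has a free subgroup.
\end{lem}

\begin{proof}
We claim that, for some $n$, every compact set with $u_{a}\ge n$ has $s_{b}\ge-n$. Otherwise there are compact sets $K_{n}$ with $u_{a}(K_{n})\ge n$ and $s_{b}(K_{n})<-n$.

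First we find continua $C_{n}\subset K_{n}\setminus Z$ with $u_{a}(C_{n})\to\infty$. By Lemma \ref{lem:size}$(ii)$ and the choice of $\ell$, there is a closed interval $J\subset[1,\ell-2]$ of length $2$ disjoint from $r(Z_{R})$. Let $k$ be the largest multiple of the period of $Z$ that is less than $n$. By Lemma \ref{lem:size}$(i)$, the set $(a^{-k}K_{n})_{R}$ contains a continuum on which $|\eta-\ell|\le1$ and $\xi-\ell$ ranges exactly over $J$. Its projection misses $Z$ and has $u_{a}\ge-1$. Let $C_{n}$ be the image of this projection under $a^{k}$.

Since $C_{n}$ misses $Z$, the numbers $u_{b}(C_{n})$ are bounded above by \eqref{equ:meet}. Moreover $s_{b}(C_{n})\to-\infty$. Thus a limit $C$ of the $C_{n}$ has $s_{b}(C)=-\infty$ by \eqref{equ:lim}, and it contains $Y_{a}$ by Lemma \ref{lem:Y}$(i)$.

By \eqref{equ:avoid} there are paths $H_{n}$ that avoid $C$ and satisfy $u_{b}(H_{n})\ge n$. They miss $Y_{a}$, so they are inert for $a$. A limit of these paths is inert for $a$ and contains $Y_{b}$. This contradicts the hypothesis and proves the claim.

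We apply the claim to the four pairs $(a^{\pm1},b^{\pm1})$. For some $n$ we obtain
\[ |K|_{a}\ge n\quad\Rightarrow\quad u_{b}(K)\ge-n\ \text{ and }\ s_{b}(K)\ge-n. \]
By \eqref{equ:meet}, every set with $|\cdot|_{b}\ge n$ then meets every set with $|\cdot|_{a}\ge n$. By \eqref{equ:avoid}, the displayed implication also holds with $a$ and $b$ exchanged.

By \eqref{equ:avoid} again, there is a path $H$ with $|H|_{b}\ge n$ that misses a given point of $Y_{a}$. Lemma \ref{lem:Y}$(i)$ gives $|H|_{a}<\infty$. Choose $n'>\max(n,|H|_{a})$. The ping-pong lemma applies to $a$ and $b$ with the families of compact sets $\mathcal X=\{|K|_{a}\ge n'\}$ and $\mathcal X'=\{|K|_{b}\ge n\}$.
\end{proof}

\begin{pro}\label{pro:fat}
Let $G$ be a subgroup of $\Hm$ without free subgroups. Suppose that $a\in G$ has a horseshoe with a fiber of positive area. Then $G$ is reducible.
\end{pro}

\begin{proof}
There are finitely many fibers of maximal area, so they are periodic. Their union $E$ is a proper closed set, since $\Sp$ is connected and not inert. Let $g\in G$, and give $b=gag^{-1}$ the conjugate horseshoe.

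Suppose that $Y_{b}$ is not contained in a fiber of $a$. By Lemmas \ref{lem:free} and \ref{lem:Y}$(ii)$, every fiber in $E$ lies in a fiber of $b$, up to a null set. The latter has maximal area too. Hence $E=gE$ modulo null sets.

Suppose now that $Y_{b}$ lies in a fiber $Z'$ of $a$. The connected set $\Sp\setminus Z'$ misses $Y_{b}$, so it lies in a fiber $Z''$ of $b$. If $Z\neq Z'$ is a fiber of $a$, then $Z''$ contains both $Z$ and the non-empty open set $\Sp\setminus(Z\cup Z')$. So $Z$ does not have maximal area. Hence $E=Z'$. In the same way $gE=Z''$, and so $E\cup gE=\Sp$.

We conclude by Lemma \ref{lem:red}.
\end{proof}

\section{Construction of a hyperbolic graph}\label{sec:graph}

The next graph is a variant of the fine curve graph of Bowden, Hensel and Webb \cite{BHW}. The idea of using area to decide which curves on the sphere are essential is due to Jia and Webb. We include a proof of hyperbolicity for our variant.

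Fix $\varepsilon=1/100$. The \emph{faces} of a continuum are its complementary components; they are open discs. The vertices of $\mathcal G$ are the continua having a face of area in $(\varepsilon,1-\varepsilon)$. Two vertices are adjacent if one contains the other. \emph{Polygonal} means piecewise geodesic.

\begin{pro}\label{pro:hyp}
The graph $\mathcal G$ is connected and Gromov hyperbolic.
\end{pro}

\begin{proof}
We use the following criterion \cite[Proposition 3.1]{Bow}. Suppose that any two vertices $x,y$ lie in a connected subgraph $L(x,y)$. Suppose that $L(x,y)$ is in a uniform neighborhood of $L(x,z)\cup L(z,y)$, and has uniformly bounded diameter when $x,y$ are equal or adjacent. Then the graph is hyperbolic.

Fix $o\in\Sp$. A \emph{lasso} is a polygonal path $\alpha:[0,1]\to\Sp$ starting at $o$, injective on $[0,1)$, and ending at a point of $\alpha(0,1)$, such that both faces have area greater than $\varepsilon$. Given a vertex $X$, choose a face $\Omega$ of area in $(\varepsilon,1-\varepsilon)$, a polygonal closed disc $D\subset\Omega$ with $m(D)>\varepsilon$ and $o\notin\partial D$, and a lasso with loop $\partial D$. This lasso is at distance at most $3$ from $X$, through $\Sp\setminus\mathrm{int}\,D$ and $\partial D$.

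For lassos $\alpha,\beta$ write $\alpha_{s}=\alpha[0,s]$ and $\beta_t=\beta[0,t]$. Let $S\subset[0,1]^{2}$ be the set of $(s,t)$ such that $\alpha_{s}\cup\beta_{t}$ has a face of area at least $1-\varepsilon$. This set is stable under decreasing the coordinates. It is open in the square, because a small increase of $s$ and $t$ creates no new face. It contains $(s,0)$ and $(0,s)$ for $s<1$, and no point with a coordinate equal to $1$. So $\partial S=\overline S\setminus S$ is an arc from $(1,0)$ to $(0,1)$.

At a point of $\partial S$, each of the two tips has just closed at most one cycle. Thus
\begin{equation}\label{equ:three}
\text{for $(s,t)\in\overline S$, some three faces of $\alpha_{s}\cup\beta_{t}$ cover an area at least $1-\varepsilon$,}
\end{equation}
where the three faces need not be distinct. In particular $L(\alpha,\beta)=\{\alpha_{s}\cup\beta_{t}\,;\ (s,t)\in\partial S\}$ consists of vertices. The vertices given by parameters near $(s,t)$ lie in a common vertex, obtained by increasing $s$ and $t$ slightly. So the $1$-neighborhood of $L(\alpha,\beta)$ is connected, and it contains $\alpha$ and $\beta$.

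Let $(s,t)\in\partial S$ and let $\gamma$ be a third lasso. Let $w$ be the first time at which $\alpha_{s}\cup\gamma_{w}\in L(\alpha,\gamma)$ or $\beta_{t}\cup\gamma_{w}\in L(\beta,\gamma)$. Then \eqref{equ:three} holds for the three pairwise unions. The three paths start at $o$, so the first homology of $X=\alpha_{s}\cup\beta_{t}\cup\gamma_{w}$ is generated by cycles in the pairwise unions. Hence two points that lie in the same face of each pairwise union lie in the same face of $X$. Therefore $X$ has a face of area at least $(1-3\varepsilon)/27>\varepsilon$, and so it is a vertex. This shows that $L(\alpha,\beta)$ lies in the $2$-neighborhood of $L(\alpha,\gamma)\cup L(\beta,\gamma)$.

Say that $\alpha$ and $\beta$ are \emph{compatible} if $\alpha\cup\beta$ is a vertex. In that case $L(\alpha,\beta)$ has diameter at most $2$. Lassos with the same loop are compatible, and disjoint loops admit compatible lassos. Let $X\subset X'$ be adjacent, with chosen discs $D\subset\Omega$ and $D'\subset\Omega'$. The face $\Omega'$ is contained in $\Omega$ or disjoint from it. So the boundary of a large polygonal disc in $\Omega$ misses $\partial D$ and $\partial D'$. The two chosen lassos are thus joined by a chain of at most five compatible steps. By the previous paragraph, their set $L$ has uniformly bounded diameter.

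The criterion now applies to uniform neighborhoods of the sets $L$.
\end{proof}

\begin{lem}\label{lem:lox}
If $a$ has a horseshoe whose fibers all have zero area, then $a$ acts on $\mathcal G$ as a hyperbolic isometry.
\end{lem}

\begin{proof}
There is an integer $c$ such that $|K|\ge-c$ for every continuum with $m(K)\ge\varepsilon$. Otherwise a limit would be an inert continuum of area at least $\varepsilon$.

Let $K,K'$ be disjoint continua of area at least $\varepsilon$. Since $Y=\Sp$, Lemma \ref{lem:Y}$(i)$ gives $|K|<\infty$. The inequalities $|a^{n}K|\ge-c$, $n\in\Z$, then show that $u(K)$ and $s(K)$ are finite and that $u(K)+s(K)\ge-2c-1$. The same holds for $K'$. From \eqref{equ:meet} we get
\[ u(K)<-s(K')\le u(K')+2c+1. \]

Associate to a vertex $X$ the number $u(D)$, with $D\subset\Omega$ chosen as in the previous proof. The disc given by another choice, or by an adjacent vertex containing $X$, is disjoint from $D$ or from the continuum $\Sp\setminus\Omega$. So this function is Lipschitz on $\mathcal G$ and independent of the choices up to a constant. Its value at $a^{n}X$ is $u(D)+n+O(1)$. Hence the distance from $X$ to $a^{n}X$ grows linearly.
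\end{proof}

\section{Construction of a linear representation}\label{sec:rep}

In this section we construct a limit of the Burau--Gassner representations in which the punctures are replaced with the area. The finite-dimensional Hermitian forms are those of Deligne and Mostow \cite{DM} and Thurston \cite{Th}. Braid signatures were brought into conservative dynamics by Gambaudo and Ghys \cite{GG}. The \emph{index} of a Hermitian form is the maximal dimension of a positive definite subspace.

\subsection{The construction method}

A \emph{graph} is now a finite connected graph embedded in $\Sp$. Let $\nu$ be a measure of total mass $5$ and let $X$ be a $\nu$-null graph. There is a flat Hermitian line bundle on $X$ with holonomy $e^{2\pi i\nu(F)}$ around each face $F$. We denote by $H(X,\nu)$ the first homology of $X$ with coefficients in this bundle. The intersection form of a regular neighborhood, multiplied by $\pm i$, is a Hermitian form on it. For a suitable choice of the sign, its index is
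\begin{equation}\label{equ:DM}
\sum_{F}\{\nu(F)\}-1,
\end{equation}
where $\{\cdot\}$ is the fractional part and the masses are not all integers \cite[Corollary 2.21]{DM}. Faces of integer mass only contribute to the radical.

We say that $X$ is \emph{fine} if all its faces have mass less than $1$. The index is then $4$. Inclusions of graphs and orientation-preserving homeomorphisms induce maps that preserve the forms. These maps are defined up to a scalar of modulus one, which we call a \emph{phase}.

If $\nu$ has finite support and atoms of mass less than $1$, we define $H(\nu)$ in the same way with $\Sp\setminus\mathrm{supp}\,\nu$ in place of $X$. It has index $4$, and it receives $H(X,\nu)$ for every $\nu$-null graph $X$.

Put $\mu=5m$, and let $X$ be a $\mu$-null fine graph. The space $H(X,\nu)$ and its form depend only on the masses of the faces. The dimension is constant and the dependence is continuous. So we can extend the elements $z\in H(X,\mu)$, linearly in $z$, to continuous families $z(\nu)$ for $\nu$ weakly close to $\mu$.

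Fix a positive subspace $V\subset H(X,\mu)$ of dimension $4$. For $\nu$ of finite support it defines a seminorm on $H(\nu)$ by
\[ \|v+w\|_{X}^{2}=\langle v,v\rangle-\langle w,w\rangle,\qquad v\in V(\nu),\quad w\perp V(\nu). \]
The seminorms given by two maximal positive subspaces are equivalent. The constant depends only on a bound for the products between orthonormal bases of the two subspaces.

\begin{lem}\label{lem:stab}
Let $\delta>0$ and fix a basis of $H(X,\mu)$. Let $k$ be a homeomorphism close enough to $Id$. Let $\nu$ be a measure of finite support, close enough to $\mu$, with $\nu(X\cup kX)=0$. Then, for a suitable phase, the map $k_{*}:H(k_{*}^{-1}\nu)\to H(\nu)$ satisfies
\[ \|k_{*}\big(z(k_{*}^{-1}\nu)\big)-z(\nu)\|_{X}<\delta \]
for all $z$ in the basis.
\end{lem}

\begin{proof}
Cover $X$ by the interiors of two families of closed discs. The first consists of disjoint discs around the vertices, each meeting $X$ in a star. The second consists of disjoint discs along the edges, each meeting $X$ in an arc. We choose them so thin that their union $N$ has small $\mu$-mass, and hence small $\nu$-mass.

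By fragmentation \cite{EK}, a homeomorphism close to $Id$ can be written as $k=k_{0}k_{1}k_{2}$. Here $k_{0}$ is supported in the interiors of the first family, $k_{1}$ in those of the second, and $k_{2}$ in $\Sp\setminus X$. Put $\nu_{0}=\nu$, $\nu_{1}=(k_{0})_{*}^{-1}\nu_{0}$ and $\nu_{2}=(k_{1})_{*}^{-1}\nu_{1}$. These measures agree outside $N$ and give it the same mass. Moving the atoms of $\nu$ slightly does not affect the statement, so we can suppose that all graphs below are null for these measures.

The map $k_{2}$ fixes $X$ pointwise and preserves its faces. Thus it sends $z(k_{*}^{-1}\nu)$ to $z(\nu_{2})$.

Consider $k_{i}$ for $i=0,1$. Let $X^{+}$ be the union of $X$ with the boundaries of the discs of the corresponding family. Let $X^{-}$ be obtained from $X^{+}$ by removing the interiors of these discs. The combinatorial types of $X^{\pm}$ do not depend on how thin the discs are.

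Suppose for a moment that the discs have mass zero, and that the other faces of $X^{+}$ have the $\mu$-masses of the faces of $X$. Then $z$ equals a cycle $z^{-}$ on $X^{-}$ modulo the radical. We extend $z^{-}$ continuously to nearby masses on the faces of $X^{-}$. By continuity of the form on $X^{+}$, the difference $z-z^{-}$ has small seminorm for both $\nu_{i}$ and $\nu_{i+1}$.

The map $k_{i}$ fixes $X^{-}$ pointwise and preserves its faces. So it sends $z^{-}(\nu_{i+1})$ to $z^{-}(\nu_{i})$. Applied to a basis of $V$, this shows that $(k_{i})_{*}$ has uniformly bounded norm. Therefore it sends $z(\nu_{i+1})$ close to $z(\nu_{i})$. We conclude by composing the three maps.
\end{proof}

\begin{pro}\label{pro:rep}
There are a non-degenerate Hermitian space $H$ of index $4$ and form-preserving maps $H(X,\mu)\to H$, for all null graphs $X$, that are compatible with inclusions up to phases. Moreover $\Hm$ has a projective representation on $H$ in which $g$ acts by an isometry $\hat g$, defined up to a phase. Up to a phase, $\hat g$ induces $g_{*}:H(X,\mu)\to H(gX,\mu)$ for each $X$.
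\end{pro}

\begin{proof}
Every null graph lies in a fine null graph, so it suffices to consider fine ones. Consider an ultrafilter on the measures of finite support and mass $5$. We call it \emph{admissible} if it converges to $\mu$ and, for every $\mu$-null graph $X$, almost all of its measures vanish on $X$. Such ultrafilters exist.

Choose one, and choose phases for all the maps $H(X,\nu)\to H(\nu)$. Define a form on $\bigoplus_{X}H(X,\mu)$ by
\[ \langle z,z'\rangle=\lim_{\nu}\,\langle z(\nu),z'(\nu)\rangle. \]
We claim that the limits are finite, and that the form does not depend on the choices, up to multiplying each summand by a phase.

Consider finitely many graphs $X_{1},\ldots,X_{n}$. If they are polygonal, they lie in a single polygonal graph, and the claim for them follows by continuity. In general there are homeomorphisms $k_{i}$, arbitrarily close to $Id$, such that the $k_{i}X_{i}$ are polygonal. Apply Lemma \ref{lem:stab} first with one fixed small $\delta$. It shows that the seminorms $\|\cdot\|_{X_{i}}$ are uniformly equivalent to seminorms defined by polygonal graphs, and hence to one another. In particular the limits are finite. Now apply it with arbitrary $\delta$. The products for the $X_{i}$ differ from those for the $k_{i}X_{i}$ by $O(\delta)$. Letting $\delta\to0$ proves the claim for $X_{1},\ldots,X_{n}$.

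The limit form has index $4$, and so does each summand. Thus no two summands are orthogonal. It follows that the phases relating two limit forms are determined by the phase of one summand. This proves the claim for the whole sum.

An element $g\in\Hm$ sends admissible ultrafilters to admissible ultrafilters. By the claim, the sum of the maps $g_{*}$ is an isometry for a suitable choice of phases, and this choice is unique up to a common factor. We let $H$ be the quotient by the radical.
\end{proof}

We replace $H$ with its completion, a Pontryagin space of index $4$. Isometries extend to it. It is separable, since by Lemma \ref{lem:stab} countably many polygonal graphs span a dense subspace.

\subsection{Properties of the representation}

\begin{defi}
An element $f\in\Hm$ is \emph{unipotent} if there are a choice of $\hat f$ and an integer $e\ge1$ such that the form is negative semidefinite on $(\hat f^{k}-1)^{e}H$ for every $k\in\Z$.
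\end{defi}

\begin{lem}\label{lem:unip}
An amenable subgroup $G$ of $\Hm$ has a finite index subgroup $G_{1}$ such that every element of $[G_{1},G_{1}]$ is unipotent.
\end{lem}

\begin{proof}
The group $\hat G$ of all the isometries $\hat g$, $g\in G$, is amenable. We claim that it preserves a finite-dimensional subspace $E$ such that $E^{\perp}$ is negative semidefinite. It is enough to prove this for the underlying real space, because $\hat G$ contains the phases. We argue by induction on the index, the case of index zero being trivial.

The maximal positive subspaces form a complete CAT$(0)$ space of finite telescopic dimension \cite{Du}. An amenable group acting on such a space preserves a flat or fixes a point at infinity \cite[Theorem 1.6]{CL}. A flat is the affine hull of finitely many points, so its elements span a finite-dimensional subspace. In the first case we take this span as $E$. In the second case the group preserves a non-zero isotropic subspace $I$ \cite[Proposition 6.1]{Du}. The space $I^{\perp}/I$ has smaller index, and we let $E$ be the preimage of the subspace given by induction.

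By the theorems of Tits \cite{Ti} and Lie--Kolchin, a finite index subgroup of $\hat G$ is triangular on $E$. Let $\hat f$ belong to its derived group, and let $e=\dim E$. Then $(\hat f^{-k}-1)^{e}E=0$, and so $(\hat f^{k}-1)^{e}H\subset E^{\perp}$.
\end{proof}

\begin{lem}\label{lem:rot}
Neither a pseudo-rotation nor a non-trivial element of finite order is unipotent.
\end{lem}

\begin{proof}
Let $p,q$ be the fixed points of $f$. Consider a graph $\Theta$ formed by three null meridians that bound two consecutive sectors of area close to $1/8$. The space $H(\Theta,\mu)$ has dimension one, and by \eqref{equ:DM} it is positive. Let $z$ be a unit vector in it. If the union of the two closed sectors meets its image under $f^{k}$ only at $p$ and $q$, then $z$ and $\hat f^{k}z$ can be pushed apart. They are therefore orthogonal.

Suppose that $f$ has finite order. By Ker\'ekj\'art\'o's theorem, and the theorem of Oxtoby and Ulam \cite{OU} applied to the quotient, $f$ is conjugate to a rotation by an area-preserving homeomorphism. Some power $f^{k}$ has angle in $[1/3,2/3]$, so $(\hat f^{k}-1)z$ is positive. A power of $\hat f$ is a scalar. Hence $\hat f^{k}$ is diagonalizable and $(\hat f^{k}-1)^{e}H=(\hat f^{k}-1)H$. So $f$ is not unipotent.

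Suppose that $f$ is a pseudo-rotation, and fix $\hat f$ and $e\ge2$. Let $\theta$, $n$ and $\gamma$ be as in Theorem \ref{teo:BCL}. For fixed $i,j$, the area of the sector between $f^{i}\gamma$ and $f^{j}\gamma$ tends to the length of the arc between $i\theta$ and $j\theta$ as $n\to\infty$. Indeed, the iterates of the sector have equal areas, and by equidistribution the proportion of them that contain any given point tends uniformly to this length.

Fix $i,j>0$ with $i\theta$ close to $1/8$ and $j\theta$ close to $1/4$, and let $\Theta=\gamma\cup f^{i}\gamma\cup f^{j}\gamma$. Let $k\theta$ decrease to $1/2$ in $\R/\Z$, and take $n$ very large with respect to $k$. The vectors $z_{t}=\hat f^{kt}z$, $0\le t\le e$, come from the graph $\bigcup_{t}f^{kt}\Theta$. Its combinatorial type is fixed, and the sectors between corresponding meridians of $f^{kt}\Theta$ and $f^{k(t+2)}\Theta$ have masses that tend to zero.

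So, along a subsequence, the products of the $z_{t}$ converge to those of vectors $w_{t}$ such that $w_{0},w_{1}$ are orthonormal and $w_{t+2}=\lambda w_{t}$ for a phase $\lambda$. This phase does not depend on $t$, because $\hat f$ is an isometry. Write
\[ (x-1)^{e}\equiv\alpha+\beta x\pmod{x^{2}-\lambda}. \]
The polynomial $x^{2}-\lambda$ has two distinct roots, so $(\alpha,\beta)\neq(0,0)$. The product of $(\hat f^{k}-1)^{e}z$ with itself tends to $|\alpha|^{2}+|\beta|^{2}>0$. As $e\geq 2$ was arbitrary, $f$ is not unipotent.
\end{proof}

\section{Proof of the theorems}

\subsection*{Proof of Theorem \ref{teo:tri}}
Let $f\in G$ have infinite order and not be a pseudo-rotation. Then it has at least three periodic points. Since $G$ is irreducible, some power of $f$ has a horseshoe by Proposition \ref{pro:twist}. All its fibers have zero area by Proposition \ref{pro:fat}. So $f$ is hyperbolic by Lemma \ref{lem:lox}.

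\subsection*{Proof of Theorem \ref{teo:main}}
Let $G$ be irreducible and amenable. Both properties pass to finite index subgroups. So we can suppose that $G\subset\Hm$ and, by Lemma \ref{lem:unip}, that every element of $[G,G]$ is unipotent.

We can also suppose that $[G,G]$ contains no hyperbolic isometry of $\mathcal G$. Indeed, suppose that $G$ contains one. Since $G$ has no free subgroups, a subgroup of index at most $2$ fixes a point of $\partial\mathcal G$. The Busemann quasicharacter of this point is non-zero exactly on the hyperbolic elements, and by amenability it is a homomorphism to $\R$ \cite[Section 3]{CCMT}.

By Theorem \ref{teo:tri}, every element of $[G,G]$ has finite order or is a pseudo-rotation. Lemma \ref{lem:rot} now gives $[G,G]=\{Id\}$.

\subsection*{Proof of Theorem \ref{teo:min}}
Suppose that an amenable group $G\subset\mathrm{Homeo}(\Sp)$ acts minimally. It preserves a probability measure. By minimality this measure has full support and no atoms. Up to conjugacy it is equal to $m$ \cite{OU}.

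The minimal sets of a finite index normal subgroup form a finite partition of $\Sp$. Since $\Sp$ is connected, every finite index subgroup acts minimally. Hence $G$ is irreducible. By Theorem \ref{teo:main}, some abelian group of orientation-preserving homeomorphisms acts minimally. But such a group preserves the fixed point set of any of its non-trivial elements, which is a non-empty proper closed set. This is a contradiction.

\section{Replacing $\Sp$ with the projective plane or the Sierpi\'nski carpet}

Theorem \ref{teo:min} passes to two spaces closely related to the sphere. For cyclic groups, the statement about the carpet is due to Aarts and Oversteegen \cite{AO}.

\begin{cor}
No amenable group acts minimally by homeomorphisms on the projective plane or on the Sierpi\'nski carpet.
\end{cor}

\begin{proof}
Given a minimal action of an amenable group on the projective plane, consider the group of all lifts to $\Sp$. It is amenable and acts minimally, which contradicts Theorem \ref{teo:min}.

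Realize the carpet as the complement in $\Sp$ of a sequence of open discs with disjoint closures and diameters tending to zero. Their boundaries are the only non-separating simple closed curves of the carpet. So they are permuted by all its homeomorphisms. Collapsing each of them to a point gives a sphere, by Moore's theorem. A minimal action on the carpet induces a minimal action on this sphere, and Theorem \ref{teo:min} applies again.
\end{proof}

\end{document}
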